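\documentclass[10pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\rH}{\mathrm H}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Groups of type VF with no cocompact action on a contractible space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group is of type VF if some subgroup of finite index has a finite classifying space. We show that such a group need not act properly and cocompactly on a contractible complex, answering a question that goes back to Serre and Brown. For every prime $p$ we construct an example in which the subgroup has index $p$ and dimension three. It has no proper cocompact action on any contractible locally compact space, and it is not a retract of a group with such an action on a contractible complex. The obstruction is a Pr\"ufer group in the second homology of a centralizer. Using transfer maps, we also construct a group of type VF for which the question has a negative answer stably, and over every non-zero commutative ring.
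\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a discrete group with a subgroup $N$ of finite index. A theorem of Serre \cite{Serre} says that if $N$ has a finite dimensional classifying space, then $G$ acts properly on a finite dimensional contractible complex. Now suppose that $N$ is \emph{of type F}, i.e.~has a finite classifying space, so that $G$ is \emph{of type VF}. Serre's complex is a product of $[G:N]$ copies of $EN$, and its quotient is usually not compact. Does $G$ nevertheless act properly and cocompactly on some contractible complex? This question goes back to the work of Serre and Brown on groups of finite virtual cohomological dimension (see \cite{Serre}, \cite{Brown79}, \cite{LN}). Its companion asks whether the dimension of the complex can be lowered to $\mathrm{vcd}(G)$.

Both questions have a strong form, in which the complex is required to be a model for the classifying space for proper actions $\underline{E}G$. Leary and Nucinkis \cite{LN} disproved the two strong forms, and Leary and Petrosyan \cite{LP} disproved the weak form of the dimension question. The groups of type VF in \cite{LN} do act cocompactly on contractible complexes, namely on level sets of Bestvina--Brady height functions. To our knowledge, the weak form of the finiteness question has remained open.

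The problem can also be posed stably. B\'arcenas, Degrijse and Patchkoria \cite{BDP} introduced stable models for $\underline{E}G$, whose cells may be attached along transfers, and showed that these attain the dimension $\mathrm{vcd}(G)$. They also showed that a stable model of finite type forces the Weyl groups of all finite subgroups to be of type $FP_\infty$. Hence groups of type VF need not have finite stable models, and again it is the weak form that remains.

\begin{definition}\rm
A \emph{weak model} for $G$ is a contractible $G$-CW-complex with finite stabilizers. It is \emph{finite} if it has finitely many orbits of cells. A \emph{finite weak stable model} for $G$ is a sequence $\ast=X^{-1}\to X^0\to\dots\to X^m\to S^0$ in the homotopy category of proper $G$-spectra with two properties. The cofiber of each $X^{n-1}\to X^n$ is a finite wedge of spectra $\Sigma^nG/H_+$ with $H$ finite, and $X^m\to S^0$ is an equivalence of underlying non-equivariant spectra.
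\end{definition}

Our main result, proven in Section \ref{sec: main}, answers the finiteness question negatively, even for actions that are not cellular. We write $N^\theta$ for the subgroup fixed by an automorphism $\theta$, and $\Z/p^\infty$ for the Pr\"ufer group $\Z[1/p]/\Z$.

\begin{theorem}\label{th: main}
For every prime $p$ there exist a group $N$ with a finite $3$-dimensional classifying space and an automorphism $\theta$ of $N$ of order $p$ such that $\rH_2(N^\theta;\Z)$ contains $\Z/p^\infty$. The group $G=N\rtimes\gen\theta$ is of type VF and has the following properties.
\begin{itemize}
\item[(1)] $G$ does not act properly and cocompactly on any locally compact Hausdorff space that is contractible, or merely $\F_p$-acyclic.
\item[(2)] No group that has $G$ as a retract admits a finite weak model.
\end{itemize}
\end{theorem}

Thus acting properly and cocompactly on a contractible space is not a commensurability invariant. It also follows that a group of type VF need not have a $\mathcal Z$-structure in the sense of \cite{Dranishnikov}. By (2), the defect cannot be removed by passing to $G\times\Z$, as a finiteness obstruction of Wall's type could. The cyclic quotient can be replaced by any non-trivial finite group (see Corollary \ref{cor: all}).

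Smith theory suggests looking for a counterexample in which the centralizer of an element of order $p$ is not virtually of type $FP$ over $\F_p$. Leary and Nucinkis asked whether this can happen, and Hamilton \cite{Hamilton} showed that it cannot. A Pr\"ufer group escapes this theorem, since it contributes only one dimension to mod $p$ homology. We detect it by using the coefficients $\Z/p^n$ for all $n$ at once.

Theorem \ref{th: main} is tied to the prime $p$. Our second result, proven in Sections \ref{sec: transfers} and \ref{sec: example}, rests on a different obstruction, which is insensitive to coefficients and to stabilization.

\begin{theorem}\label{th: stable}
There exists a group $G$ with a normal subgroup of type F and index $56$ such that the following hold.
\begin{itemize}
\item[(1)] No proper cocompact $G$-CW-complex is acyclic over a non-zero commutative ring.
\item[(2)] The module $\Z$ has no finite resolution by finite sums of modules $\Z[G/H]$ with $H$ finite.
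\item[(3)] $G$ has no finite weak stable model.
\end{itemize}
\end{theorem}

Both theorems come from one construction, given in Section \ref{sec: construction}. As in \cite{BB} and \cite{LN}, we take the kernel of a height function associated to a right-angled Artin group. Our flag complex, however, is infinite and periodic, and the height function is defined on the extension of the Artin group by the translation. This extension is a graph-wreath product in the sense of \cite{KMartino}. The flag complexes are mapping telescopes of equivariant self-maps, a device due to Conner and Floyd \cite{CF}. The obstruction behind Theorem \ref{th: stable} is of the kind that Swan \cite{Swan} used for Steenrod's problem.

Our results concern cocompactness only. They do not decide whether a group with a finite dimensional weak model has a finite dimensional model for $\underline{E}G$ (see \cite{KMislin}).

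\section{Fixed subgroups and Euler characters}

Throughout this section, let $Q$ be a finite group acting on a group $N$ of type F, and put $G=N\rtimes Q$. Serre's construction provides a finite dimensional model $X$ for $\underline{E}G$ (see \cite[VIII.11]{Brown}). The quotient $B=X/N$ is a $K(N,1)$ with a cellular $Q$-action.

An action on a locally compact Hausdorff space is \emph{proper} if each compact set meets its $g$-translate for only finitely many $g$. For such spaces we use \v{C}ech cohomology, and \emph{$\F_p$-acyclic} means having the mod $p$ cohomology of a point. By the \emph{$p$-torsion} of an abelian group we mean the subgroup of elements of $p$-power order.

\begin{lemma}\label{lemma: bockstein}
Let $K\to Z$ be a map of CW-complexes that is surjective on $\rH_{k+1}(-;\Z/p^n)$ for all $n$. If $\rH_k(K;\Z)$ is finitely generated, then the $p$-torsion of $\rH_k(Z;\Z)$ is finite.
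\end{lemma}

\begin{proof}
An element of $\rH_k(Z;\Z)$ of order $p^n$ is the Bockstein of a class in $\rH_{k+1}(Z;\Z/p^n)$. That class lifts to $K$. The given element therefore lies in the image of the torsion subgroup of $\rH_k(K;\Z)$, which is finite.
\end{proof}

We will use the localization theorem in the following form (see \cite[\S 4]{Quillen}). Let $Q$ have prime order $p$, let $u$ be a generator of $\rH^2(Q;\F_p)$, and let $Z$ be a compact Hausdorff $Q$-space or a finite dimensional $Q$-CW-complex. Then restriction to the fixed set is a natural isomorphism
\begin{equation}\label{eq: loc}
\rH^*_Q(Z;\F_p)[u^{-1}]\xrightarrow{\ \cong\ }\rH^*(Q;\F_p)[u^{-1}]\otimes_{\F_p}\rH^*(Z^Q;\F_p),
\end{equation}
where $\rH^*_Q$ denotes Borel cohomology.

\begin{proposition}\label{prop: prufer}
Suppose that $Q=\gen\theta$ has prime order $p$, and that $G$ acts properly and cocompactly on an $\F_p$-acyclic locally compact Hausdorff space $Y$. Then the $p$-torsion of $\rH_k(N^\theta;\Z)$ is finite for every $k$.
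\end{proposition}

\begin{proof}
Choose a compactly supported continuous function $Y\to[0,1]$ whose translates have no common zero. After normalization, these translates form a partition of unity indexed by $G$. It defines a $G$-map from $Y$ to the nerve of their supports. The barycentric subdivision of this nerve is a proper $G$-CW-complex, so we obtain a $G$-map $Y\to X$. Let
\[ f\colon \overline Y=Y/N\longrightarrow B \]
be the induced $Q$-map. The space $\overline Y$ is compact Hausdorff.

The torsion-free group $N$ acts freely and properly on the $\F_p$-acyclic spaces $Y$ and $X$. By the Cartan--Leray spectral sequence, $f$ is an isomorphism in mod $p$ cohomology, and hence in mod $p$ Borel cohomology. By (\ref{eq: loc}), the map $f^Q\colon\overline Y^Q\to B^Q$ is an isomorphism in mod $p$ cohomology. The five lemma extends this to the coefficients $\Z/p^n$ for all $n$.

Since $\overline Y^Q$ is compact, $f^Q$ factors through a finite subcomplex $K$ of $B^Q$. Therefore
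\[ \rH^*(B^Q;\Z/p^n)\longrightarrow\rH^*(K;\Z/p^n) \]
is injective for all $n$. For CW-complexes, cohomology with these coefficients is obtained from homology by applying $\mathrm{Hom}(-,\Z/p^n)$, which is exact and faithful on $\Z/p^n$-modules. So $K\to B^Q$ is surjective on $\rH_*(-;\Z/p^n)$. By Lemma \ref{lemma: bockstein}, the $p$-torsion of $\rH_k(B^Q;\Z)$ is finite.

It remains to find a $K(N^\theta,1)$ among the components of $B^Q$. As $N$ acts freely, the preimage of $B^Q$ in $X$ is the disjoint union of the subcomplexes $X^{g\theta}$ for $g\in N$. These are permuted by $N$, and the stabilizer of the contractible complex $X^\theta$ is $N^\theta$. Hence $X^\theta/N^\theta$ is such a component.
\end{proof}

For cellular actions, no assumption on the group is needed.

\begin{proposition}\label{prop: cellular}
Let $\Lambda$ be a group with a finite weak model, let $\theta\in\Lambda$ have prime order $p$, and let $C$ be its centralizer. Then the $p$-torsion of $\rH_k(C;\Z)$ is finite for every $k$.
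\end{proposition}

\begin{proof}
Let $Y$ be the model. By Smith theory, $Y^\theta$ is $\F_p$-acyclic, and hence $\Z/p^n$-acyclic for all $n$. If $H$ is a finite subgroup, then $(\Lambda/H)^\theta$ consists of at most $|H|$ orbits of $C$. So $C$ acts cocompactly on $Y^\theta$ with finite stabilizers, and each integral homology group of $EC\times_CY^\theta$ is finitely generated. Now apply Lemma \ref{lemma: bockstein} to $EC\times_CY^\theta\to BC$.
\end{proof}

We now turn to the second obstruction. The \emph{Euler character} of $N$ is the element
\[ \chi_Q(N)=\sum_k(-1)^k[\rH_k(N;\Q)] \]
of the rational representation ring of $Q$. Let $\mathrm{Perm}(Q)$ be the subgroup of this ring generated by the representations $\Q[Q/H]$.

\begin{proposition}\label{prop: perm}
If $\chi_Q(N)\notin\mathrm{Perm}(Q)$, then $G$ satisfies (1), (2) and (3) of Theorem \ref{th: stable}.
\end{proposition}

\begin{proof}
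Suppose that a proper cocompact $G$-CW-complex $Y$ is acyclic over a non-zero commutative ring. Its augmented chain complex over that ring is contractible. So $Y$ is acyclic over a residue field, and hence over a prime field $\F$. The $Q$-map $Y/N\to B$ is then an $\F$-homology isomorphism. Both spaces have finitely generated integral homology, so it is a rational homology isomorphism too. Thus $\chi_Q(N)$ is the alternating sum of the rational chain groups of the finite $Q$-CW-complex $Y/N$, and lies in $\mathrm{Perm}(Q)$. This proves (1).

A resolution as in (2) is free over $\Z N$. Its $N$-coinvariants form a finite complex of finitely generated permutation $\Z Q$-modules with homology $\rH_*(N;\Z)$, which gives the same contradiction. Finally, for a finite weak stable model, the groups $\rH_n(X^n/X^{n-1};\Z)$ of the underlying spectra form a resolution as in (2).
\end{proof}

\section{Periodic complexes and right-angled Artin groups}\label{sec: construction}

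Throughout this section, let $Q$ be a finite group and let $\gen t$ be an infinite cyclic group.

\begin{definition}\rm
A \emph{periodic $Q$-complex} is the order complex $L$ of a non-empty poset with an action of $Q\times\gen t$, such that $\gen t$ acts freely and cocompactly on $L$.
\end{definition}

Such a complex is flag, and its simplices carry invariant orderings. In particular, an element that preserves a simplex fixes its vertices. The fixed set $L^Q$ is a full subcomplex, and it is again periodic if it is non-empty.

Our examples arise as follows. Let $f$ be a cellular $Q$-self-map of a finite $Q$-CW-complex $K$. Its mapping torus is $Q$-homotopy equivalent to a finite simplicial complex of the same dimension on which $Q$ acts admissibly, meaning that stabilizers fix simplices pointwise (see \cite[Section 5]{LP}). Pull the infinite cyclic cover of the mapping torus back to this complex, and let $L_f$ be the order complex of the face poset of the result. Then $L_f$ is a periodic $Q$-complex. It is equivariantly homotopy equivalent to the bi-infinite mapping telescope of $f$.

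For a periodic $Q$-complex $L$, let $A_L$ be the right-angled Artin group generated by the vertices of $L$, in which adjacent vertices commute. We refer to \cite{Charney} for background. The facts we use extend from finite to infinite $L$ by taking the union over the finite full subcomplexes. Put
\[ \Gamma_L=A_L\rtimes\gen t, \]
and let $h\colon\Gamma_L\to\Z$ send $t$ and every vertex of $L$ to $1$. We define
\[ N_L=\ker h. \]
The group $Q$ acts on $\Gamma_L$ by permuting the vertices and fixing $t$, and it preserves $N_L$. Note that $\Gamma_L=N_L\rtimes\gen t$.

\begin{proposition}\label{prop: finite}
There exist a finite complex $Z$ with $\dim Z\leq\dim L$ and a map $L\to Z$ whose mapping cone is a $K(N_L,1)$. In particular, $N_L$ is of type F if $L$ is homotopy equivalent to a finite complex, and $Z$ is a $K(N_L,1)$ if $L$ is contractible.
\end{proposition}

\begin{proof}
For a simplex $\sigma$ of $L$, possibly empty, let $A_\sigma$ be the free abelian subgroup generated by its vertices. Let $\mathcal B$ be the order complex of the poset of all cosets $gA_\sigma$ in $A_L$. This is the Davis realization of the right-angled building of $A_L$, so it is contractible (see \cite{Davis}). The group $\Gamma_L$ acts on $\mathcal B$ by
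\[ gt^n\cdot g'A_\sigma=g\,t^n(g')A_{t^n\sigma}. \]
Let $\mathcal B_0$ be the subcomplex spanned by the cosets with $\sigma\neq\emptyset$.

Every simplex of $\mathcal B_0$ is a translate of a chain $A_{\sigma_0}\subset\dots\subset A_{\sigma_j}$, so there are finitely many $\Gamma_L$-orbits of simplices. No non-trivial power of $t$ preserves $\sigma_0$, so the stabilizer of this chain is $A_{\sigma_0}$. Since $h(A_{\sigma_0})=\Z$, its $\Gamma_L$-orbit is a single $N_L$-orbit, with stabilizers isomorphic to $\Z^{\dim\sigma_0}$. Up to homotopy, the Borel construction $EN_L\times_{N_L}\mathcal B_0$ is therefore built from finitely many products of a $j$-simplex with a torus of dimension $\dim\sigma_0$ (see \cite[Section 6.1]{Geoghegan}). As $j+\dim\sigma_0\leq\dim\sigma_j$, it is homotopy equivalent to a finite complex $Z$ of dimension at most $\dim L$.

The remaining vertices of $\mathcal B$ are the singletons $\{g\}$. No two of them are adjacent, and the link of each is the barycentric subdivision of $L$. They form one $\Gamma_L$-orbit, in which $\{1\}$ has stabilizer $\gen t$. Hence they form one free $N_L$-orbit. It follows that the aspherical space $EN_L\times_{N_L}\mathcal B$ is obtained from $Z$, up to homotopy, by attaching a single cone on $L$.
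\end{proof}

Next we compute homology. The analogous computation for Bestvina--Brady groups is due to Leary and Saadeto\u{g}lu \cite{LS}. Let $(\widetilde C_*(L),\partial)$ be the augmented simplicial chain complex of $L$, and define a chain complex $D_*(L)$ by
\[ D_k(L)=\widetilde C_{k-1}(L),\qquad \delta=(t-1)\partial. \]
Since $\gen t$ acts freely on $L$, multiplication by $t-1$ is injective on $D_k(L)$ for $k\geq1$.

\begin{lemma}\label{lemma: homology}
There is a $Q$-equivariant isomorphism $\rH_*(N_L;\Z)\cong\rH_*(D_*(L))$. Let $a,b,c,d$ be distinct vertices such that $a$ and $b$ are both smaller than $c$ and $d$. Then $ab^{-1}$ and $cd^{-1}$ form a basis of a subgroup $\Z^2$ of $N_L$, whose fundamental class is represented by
\[ [a,c]-[b,c]-[a,d]+[b,d]\in D_2(L). \]
\end{lemma}

\begin{proof}
Let $\Sigma$ be the universal cover of the Salvetti complex of $A_L$. It is a contractible cube complex on which $\Gamma_L\rtimes Q$ acts. Its cellular chains are
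\[ C_k(\Sigma)=\Z A_L\otimes\widetilde C_{k-1}(L)=\Z\Gamma_L\otimes_{\Z\gen t}\widetilde C_{k-1}(L), \]
with boundary
\[ 1\otimes[v_0,\dots,v_j]\longmapsto\sum_i(-1)^i(v_i-1)\otimes[v_0,\dots,\widehat{v_i},\dots,v_j]. \]
This is a free resolution of $\Z$ over $\Z N_L$. The map $\gamma\otimes x\mapsto t^{h(\gamma)}x$ identifies its $N_L$-coinvariants with $D_*(L)$, because $h(v_i)=1$.

The elements $ab^{-1}$ and $cd^{-1}$ commute, and they are independent in the abelianization of $A_L$. The edge paths that spell them have the chains $1\otimes a-ab^{-1}\otimes b$ and $1\otimes c-cd^{-1}\otimes d$. The product of these two paths consists of four squares of $\Sigma$ and projects to the fundamental cycle of the torus. All group elements that occur as coefficients have height zero, which gives the formula.
\end{proof}

The last lemma of this section is the counterpart of the description of centralizers in \cite{LN}.

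\begin{lemma}\label{lemma: fixed}
If $L^Q$ is non-empty, then the subgroup of $N_L$ fixed by $Q$ is $N_{L^Q}$.
\end{lemma}

\begin{proof}
It suffices to show that every fixed element $g\neq1$ of $A_L$ lies in $A_{L^Q}$. Consider the vertices $v$ such that some shortest word for $g$ begins with $v^{\pm1}$. Any two shortest words for $g$ differ by interchanges of adjacent commuting letters, so these vertices span a simplex. This simplex is $Q$-invariant, and hence its vertices are fixed. We can therefore remove a fixed first letter from $g$ and conclude by induction on the length.
\end{proof}

\section{Type VF versus cocompact actions}\label{sec: main}

Throughout this section, let $Q=\gen\theta$ be cyclic of prime order $p$. We prove Theorem \ref{th: main} in two steps. First we produce a fixed subgroup whose second homology contains $\Z[1/p]$. Then we kill one non-zero element of $\Z[1/p]$ by an HNN extension.

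\subsection{The periodic complex}

\begin{lemma}\label{lemma: telescope}
There exists a contractible periodic $Q$-complex $L$ of dimension three such that $\rH_1(L^Q;\Z)\cong\Z[1/p]$. Moreover, $L^Q$ has vertices $a,b,c,d$ as in Lemma \ref{lemma: homology} for which the cycle
\[ z=[a,c]-[b,c]-[a,d]+[b,d] \]
is non-zero in $\rH_1(L^Q;\Z)$.
\end{lemma}

\begin{proof}
Let $K$ be the union of $p$ discs $e_1,\dots,e_p$ along their common boundary $S^1$. Let $Q$ fix $S^1$ and permute the discs cyclically. The product of the characteristic maps in $\pi_2(K,S^1)$ is represented by a map $e_1\to K$ that has degree $p$ on $S^1$ and cellular chain $e_1+\dots+e_p$. Extend it to a cellular $Q$-map $f\colon K\to K$.

The complex $K$ is simply connected, and $\rH_2(K;\Z)$ is generated by the differences $e_i-e_j$, which $f$ kills. So the telescope of $f$ is simply connected and acyclic, hence contractible. Its fixed set is the telescope of a map $S^1\to S^1$ of degree $p$, whose first homology is $\Z[1/p]$. Thus $L_f$ satisfies the first assertion.

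Recall that $L_f$ is the order complex of the face poset of a simplicial complex. In the fixed subcomplex of the latter, choose an embedded edge loop $\gamma$ with non-zero homology class. Cut $\gamma$ at two vertices $a,b$ into arcs $\gamma_1,\gamma_2$. Adjoin to the poset a new maximal element $c$ lying above exactly the simplices of $\gamma_1$, and a new maximal element $d$ lying above exactly those of $\gamma_2$. Do the same for all $\gen t$-translates, and let $Q$ fix the new elements. The resulting periodic complex $L$ is obtained from $L_f$ by attaching $2$-dimensional cones on fixed arcs. This changes neither the dimension nor the homotopy types of the complex and its fixed set. In $L^Q$, the cycle $z$ is homologous to $\pm\gamma$.
\end{proof}

\subsection{The proof of Theorem \ref{th: main}}

Let $L$ be as in Lemma \ref{lemma: telescope}. Put $C_0=N_{L^Q}$, which is the fixed subgroup of $N_L$ by Lemma \ref{lemma: fixed}. It contains
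\[ T=\gen{ab^{-1},cd^{-1}}\cong\Z^2 \]
and also $tTt^{-1}$. Define the HNN extension
\[ N=\gen{\,N_L,s\mid sxs^{-1}=txt^{-1}\text{ for all }x\in T\,}, \]
where $txt^{-1}\in N_L$ is computed in $\Gamma_L$. By Proposition \ref{prop: finite}, $N_L$ has a finite classifying space of dimension at most three. Attaching $S^1\times S^1\times[0,1]$ to it gives a finite $3$-dimensional $K(N,1)$. Since $\theta$ fixes both associated subgroups pointwise, it extends to an automorphism of $N$ of order $p$ with $\theta(s)=s$.

We claim that $N^\theta=\gen{C_0,s}$. Let $g=g_0s^{\epsilon_1}g_1\cdots s^{\epsilon_n}g_n$ be a reduced expression for a fixed element. If $n=0$, then $g\in C_0$. Otherwise, applying $\theta$ gives a second reduced expression for $g$. By Britton's lemma, $\theta(g_0)=g_0w$ for some $w$ in $T$ or $tTt^{-1}$. As $w$ is fixed, we have $g_0=\theta^p(g_0)=g_0w^p$, and so $w=1$. Hence $g_0\in C_0$, and $(g_0s^{\epsilon_1})^{-1}g$ is a fixed element with a shorter reduced expression. The claim follows by induction.

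Both associated subgroups lie in $C_0$. So Britton's lemma also shows that $N^\theta$ is the HNN extension of $C_0$ along the same isomorphism. Its Mayer--Vietoris sequence contains
\begin{equation}\label{eq: mv}
\rH_2(T;\Z)\longrightarrow\rH_2(C_0;\Z)\longrightarrow\rH_2(N^\theta;\Z).
\end{equation}
Let $Z_1$ and $B_1$ denote the simplicial $1$-cycles and $1$-boundaries of $L^Q$. We apply Lemma \ref{lemma: homology} to $L^Q$. Since $t-1$ is injective on $0$-chains, it gives
\[ \rH_2(C_0;\Z)=Z_1/(t-1)B_1. \]
By the same lemma, the two embeddings of $T$ carry its fundamental class to $z$ and $tz$. Hence the image of the first map in (\ref{eq: mv}) is generated by $(t-1)z$. It follows that $\rH_2(N^\theta;\Z)$ contains
\[ \frac{Z_1}{(t-1)(B_1+\Z z)}\ \supseteq\ \frac{(t-1)Z_1}{(t-1)(B_1+\Z z)}\ \cong\ \frac{Z_1}{B_1+\Z z}, \]
where we used that $t-1$ is injective on $1$-chains. The last group is the quotient of $\Z[1/p]$ by a non-zero cyclic subgroup. It therefore contains $\Z/p^\infty$.

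Statement (1) now follows from Proposition \ref{prop: prufer}. For (2), suppose that $G$ is a retract of $\Lambda$. The retraction maps the centralizer $C_\Lambda(\theta)$ onto $C_G(\theta)=N^\theta\times Q$. So $N^\theta$ is a retract of $C_\Lambda(\theta)$, and $\rH_2(C_\Lambda(\theta);\Z)$ contains $\Z/p^\infty$. By Proposition \ref{prop: cellular}, $\Lambda$ has no finite weak model. \qed

\begin{corollary}\label{cor: all}
Every non-trivial finite group $F$ acts on a group $N'$ of type F in such a way that $N'\rtimes F$ has no proper cocompact action on a contractible locally compact Hausdorff space.
\end{corollary}

\begin{proof}
Choose a subgroup $Q=\gen\theta$ of $F$ of prime order, and let $N$ be as in Theorem \ref{th: main}. Let $N'\cong N^{[F:Q]}$ be the group of $Q$-equivariant maps $F\to N$, on which $F$ acts by right translation. As a group with $Q$-action, $N'$ has $N$ as a direct factor. So $N^\theta$ is a direct factor of $(N')^\theta$. Now apply Proposition \ref{prop: prufer} to the finite index subgroup $N'\rtimes Q$.
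\end{proof}

\section{Transfers and finite stable models}\label{sec: transfers}

In this section $Q$ is again an arbitrary finite group. A $\Z Q$-lattice is called \emph{invertible} if it is a direct summand of $\Z[S]$ for some finite $Q$-set $S$. We use transfers to realize every such lattice in an Euler character.

\begin{lemma}\label{lemma: transfer}
For every invertible lattice $M$ there exists a simply connected periodic $Q$-complex whose reduced integral homology is $M$, concentrated in degree $2|Q|$.
\end{lemma}

\begin{proof}
Write $M$ as the image of an idempotent $Q$-endomorphism $e$ of $\Z[S]$, with $e(s)=\sum_{s'}e_{s,s'}s'$. Let $R=\C Q$, let $S^R$ be its one-point compactification, and put $K=S_+\wedge S^R$. This is a simply connected finite $Q$-CW-complex. Since $Q$ preserves the orientation of $R$, the reduced homology of $K$ is $\Z[S]$ in degree $2|Q|$.

Let $J$ be the $Q$-set of triples $(s,s',j)$ with $1\leq j\leq|e_{s,s'}|$. Every subgroup of $Q$ is the stabilizer of a non-zero vector of $R$. Placing different orbits on spheres of different radii, we can therefore embed $J$ equivariantly in $R$. Place the point $(s,s',j)$ in the copy of $R$ indexed by $s$, and collapse the complement of small balls around these points. This gives the Pontryagin--Thom transfer
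\[ K\longrightarrow J_+\wedge S^R. \]
Next, map the sphere indexed by $(s,s',j)$ to the sphere of $K$ indexed by $s'$. Use the identity if $e_{s,s'}>0$. If $e_{s,s'}<0$, use the reflection in the real hyperplane orthogonal to a chosen non-zero $Q$-fixed vector. The composite is a $Q$-map $K\to K$ that induces $e$ on homology.

Let $f$ be an equivariant cellular approximation of this map. The telescope of $f$ is simply connected, and its reduced homology is the colimit of $\Z[S]$ under iteration of $e$, which is $M$. So we can take $L_f$.
\end{proof}

\begin{theorem}\label{th: realization}
For every invertible $\Z Q$-lattice $M$ there exists a group $N$ of type F with a $Q$-action such that
\[ \chi_Q(N)\equiv-[M\otimes\Q]\pmod{\mathrm{Perm}(Q)}. \]
\end{theorem}

\begin{proof}
Let $L$ be as in Lemma \ref{lemma: transfer}, and put $N=N_L$. Non-equivariantly, $L$ is homotopy equivalent to a finite wedge of spheres. So $N$ is of type F by Proposition \ref{prop: finite}.

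To compute the Euler character we rescale the cells, as Davis and Leary do in \cite{DL}. Multiplication by $(t-1)^k$ in degree $k$ is an injective $Q$-equivariant chain map
\[ (D_*(L),\delta)\longrightarrow(\widetilde C_{*-1}(L),\partial). \]
In degree $k$, its cokernel has a filtration with $k$ successive quotients. Each of these is the permutation module on the finite set of $\gen t$-orbits of $(k-1)$-simplices. Hence the Euler characters of the two complexes agree modulo $\mathrm{Perm}(Q)$. The first is $\chi_Q(N)$ by Lemma \ref{lemma: homology}, and the second is $-[M\otimes\Q]$.
\end{proof}

\section{An Example}\label{sec: example}

Consider the group of order $56$
\[ Q=\gen{x,y\mid x^7=y^8=1,\ yxy^{-1}=x^{-1}}. \]
By Theorem \ref{th: realization} and Proposition \ref{prop: perm}, Theorem \ref{th: stable} will follow once we find an invertible $\Z Q$-lattice $M$ with $[M\otimes\Q]\notin\mathrm{Perm}(Q)$. We build it one prime at a time, in the spirit of Dress \cite{Dress}.

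The subgroup $C=\gen{x,y^2}$ is cyclic of order $28$. None of its twelve faithful characters is invariant under $y$, so they induce six irreducible complex representations of $Q$ of dimension two. Fix one of them and call it $\rho$. Every non-trivial subgroup of $Q$ contains $x$ or the central involution $y^4$, and neither of these fixes a non-zero vector of $\rho$. So the multiplicity of $\rho$ in $\C[Q/H]$ is $2$ if $H$ is trivial and $0$ otherwise. We conclude that \emph{$\rho$ has even multiplicity in every element of $\mathrm{Perm}(Q)$}.

Let $\zeta$ be a primitive seventh root of unity and put $V=\Q(\zeta,i)$. Let $\sigma$ be the automorphism of this field that inverts $\zeta$ and fixes $i$. The element $\pi=\zeta+\zeta^2+\zeta^4$ satisfies $\pi\sigma(\pi)=2$. Define
\[ x\cdot v=\zeta v,\qquad y\cdot v=\frac{1+i}{\pi}\,\sigma(v). \]
Then $y^2$ acts as multiplication by $(1+i)^2/2=i$, and $V$ becomes a rational representation of $Q$. Its restriction to $C$ is the sum of the twelve faithful characters. Hence $\rho$ has multiplicity one in $V$. Any representation of $Q$ with this restriction is the sum of the six induced representations above. So, over any field of characteristic zero, it is isomorphic to the scalar extension of $V$. Put
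\[ W=V\oplus\Q[Q/\gen{y^4}]\oplus\Q[Q/\gen x]. \]
The multiplicity of $\rho$ in $W$ is one, so $[W]\notin\mathrm{Perm}(Q)$. Below, $\Z_\ell$ and $\Q_\ell$ denote the $\ell$-adic integers and numbers.

\begin{lemma}\label{lemma: local}
For $\ell=2$ and $\ell=7$, the module $W\otimes\Q_\ell$ contains a full $\Z_\ell Q$-lattice $M_\ell$ that is a direct summand of a permutation module.
\end{lemma}

\begin{proof}
It suffices to find a summand $E$ of $\Z_\ell Q$ and a summand $E'$ of $\Z_\ell[Q/\gen{y^4}]\oplus\Z_\ell[Q/\gen x]$ such that
\[ E\otimes\Q_\ell\cong(V\otimes\Q_\ell)\oplus(E'\otimes\Q_\ell). \]
Indeed, $M_\ell$ can then be taken to be the direct sum of $E$ and a complement of $E'$.

Over $\Z_2$, the polynomial $X^7-1$ is the product of $X-1$ and two irreducible cubics, which are interchanged by inverting the roots. Let $U$ be the summand of $\Z_2\gen x$ belonging to one of the cubics, and put $E=\mathrm{ind}_{\gen x}^QU$. Decompose $E\otimes\Q_2$ into the eigenspaces of $y^4$. On the $(-1)$-eigenspace, each faithful character of $C$ occurs once, so this eigenspace is $V\otimes\Q_2$. The $(+1)$-eigenspace is the scalar extension of $E'=\mathrm{ind}_{\gen{x,y^4}}^QU$, where $y^4$ acts trivially on $U$. This is a summand of $\Z_2[Q/\gen{y^4}]$.

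Over $\Z_7$ the number $2$ is a square, so $X^2-\sqrt2X+1$ divides $X^8-1$. Let $U$ be the corresponding summand of $\Z_7\gen y$. On it, $y^2$ has eigenvalues $i$ and $-i$. Put $E=\mathrm{ind}_{\gen y}^QU$. The $x$-invariants of $E\otimes\Q_7$ are the scalar extension of $E'=U$, regarded as a summand of $\Z_7[Q/\gen x]$. On their complement, each faithful character of $C$ occurs once, so the complement is $V\otimes\Q_7$.
\end{proof}

A lattice can be modified arbitrarily at finitely many primes. So there is a full $\Z Q$-lattice $M$ in $W$ whose completions at $2$ and $7$ are $M_2$ and $M_7$. At every other prime the completion is projective, because $|Q|$ is invertible there. Thus $M\otimes\Z_\ell$ is a summand of a permutation module for every prime $\ell$. Now consider the evaluation map
\[ \varepsilon\colon\bigoplus_{H\leq Q}\Z[Q/H]\otimes M^H\longrightarrow M. \]
Its source is a permutation module, and it is surjective on $H$-invariants for every $H$. The same holds after tensoring with $\Z_\ell$. So every map from a permutation $\Z_\ell Q$-module to $M\otimes\Z_\ell$ lifts along $\varepsilon\otimes\Z_\ell$, and therefore $\varepsilon\otimes\Z_\ell$ splits. The class of $\varepsilon$ in the finitely generated abelian group $\mathrm{Ext}^1_{\Z Q}(M,\ker\varepsilon)$ thus vanishes at every prime, and hence is zero. We conclude that $M$ is invertible. Since $M\otimes\Q=W$, this completes the proof of Theorem \ref{th: stable}. \qed

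\end{document}
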